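\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A short proof of the Bogolyubov-Ruzsa lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that, in any Abelian group, $|A+A| \leq K|A|$ forces $2A-2A$ to contain a proper coset progression of dimension $O(\log^32K)$ and size at least $\exp(-O(\log^{3+o(1)}2K))|A|$.  The only results quoted are Plancherel's theorem and Hoeffding's inequality.
\end{abstract}

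\maketitle

\section{Introduction}

In \cite{San12} Sanders used the sampling method of Croot and Sisask \cite{CS10} to prove a quasi-polynomial Bogolyubov-Ruzsa lemma in every Abelian group.  The aim of this note is to show that most of the machinery in that proof can be replaced by a second round of sampling, this time of characters.  The bounds improve as a side effect, and we obtain the following.

\begin{theorem}[Bogolyubov-Ruzsa lemma]\label{thm.main}
Let $A$ and $S$ be finite non-empty subsets of an Abelian group $G$, with $|A+S| \leq K\min\{|A|,|S|\}$.  Then there is a proper symmetric coset progression $M \subset (A-A)+(S-S)$ with
\begin{equation*}
\dim M = O(\log^32K) \quad\text{and}\quad |M| \geq \exp\big(-O(\log^32K\,\log(2\log 2K))\big)|A+S|.
\end{equation*}
\end{theorem}

The main theorem of \cite{San12} is the same statement with the exponent $6$ in place of $3$.

Results of this kind descend from Bogolyubov \cite{Bog39}, who treated dense sets, and from Ruzsa's proof \cite{Ruz94} of Fre{\u\i}man's theorem.  Green and Ruzsa \cite{GR07} dealt with general Abelian groups, and Schoen \cite{Sch11} found the first bounds on the dimension which grow more slowly than any power of $K$.

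For a set of density $\alpha$ in a finite group there has been recent progress.  Fei \cite{Fei26}, and independently Hosseini, Kelley and Lovett \cite{HKL26}, find a Bohr set of rank $O(\log^32\alpha^{-1})$ in $2A-2A$.  With more summands in $\F_2^n$, codimension $O(\log^22\alpha^{-1})$ is reached in \cite{HKL26} and by Polcyn, Reiher and Schoen \cite{PRS26}.  These arguments finish by applying Chang's theorem \cite{Cha02} in the ambient group.  They do not by themselves give Theorem \ref{thm.main}, because a set of small doubling in a general group need not have a suitably dense model \cite{GR07}.

It is this difficulty that accounts for most of \cite{San12}.  There, Pl{\"u}nnecke's inequality and a covering lemma are used to produce a set of polynomial growth, which is placed in a regular Bohr set.  A relative form of Chang's theorem is applied inside that Bohr set, and a progression is then extracted using the theorems of John and Minkowski.  The survey \cite{San13} also passes through polynomial growth and Bohr sets.  We need none of these tools, nor any Fre{\u\i}man isomorphism or moment beyond the second.  The step which makes this possible is Proposition \ref{prop.char}.

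After fixing notation we outline the proof in \S\ref{sec.sketch}, where we also say which ideas are borrowed.  The proof itself occupies \S\S\ref{sec.ap}--\ref{sec.pf}, and some remarks follow in \S\ref{sec.rem}.

\section{Notation}

Throughout, $G$ is a discrete Abelian group, possibly infinite, and all implied constants are absolute.  A \emph{symmetric coset progression} of dimension $k \geq 0$ is a set
\begin{equation*}
M=\{h+l_1x_1+\dots+l_kx_k: h \in H,\ l_j \in \Z,\ |l_j| \leq L_j\},
\end{equation*}
where $H$ is a finite subgroup of $G$, the $x_j$ lie in $G$, and the $L_j$ are positive integers.  It is \emph{proper} if the sums listed are distinct, so that $|M|=|H|\prod_j(2L_j+1)$.

Norms and inner products of functions on $G$ are taken with respect to counting measure, and translation is denoted by $\rho_x(f)(y):=f(y+x)$.  Given a non-zero, finitely supported $f:G \rightarrow \R$ we put
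\begin{equation*}
\|x\|_f:=\frac{\|\rho_x(f)-f\|_2}{\|f\|_2} \quad\text{and}\quad B_t:=\{x \in G: \|x\|_f \leq t\}.
\end{equation*}
We call the sets $B_t$ the \emph{balls of $f$}.  Translations are isometries, so $\|-x\|_f=\|x\|_f$ and $\|x+y\|_f \leq \|x\|_f+\|y\|_f$.  The balls are therefore symmetric, contain $0$, and satisfy $B_s+B_t \subset B_{s+t}$.  Expanding the square shows that
\begin{equation}\label{eqn.ball}
x \in B_1 \quad\text{if and only if}\quad \langle \rho_x(f),f\rangle \geq \tfrac{1}{2}\|f\|_2^2.
\end{equation}
In particular $B_1$ lies in $\supp f - \supp f$ and is finite.

Let $\wh{G}$ be the compact group of homomorphisms from $G$ to the unit circle, with Haar probability measure $d\gamma$, and let $\wh{f}(\gamma):=\sum_y{f(y)\overline{\gamma(y)}}$.  Plancherel's theorem \cite[Chapter 1]{Rud62} states that $\int{|\wh{f}(\gamma)|^2d\gamma}=\|f\|_2^2$.  Thus $d\sigma:=\|f\|_2^{-2}|\wh{f}(\gamma)|^2d\gamma$ is a probability measure on $\wh{G}$.  Applying the theorem to $\rho_x(f)-f$, whose transform is $(\gamma(x)-1)\wh{f}(\gamma)$, gives
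\begin{equation}\label{eqn.plan}
\|x\|_f^2=\int{|1-\gamma(x)|^2d\sigma(\gamma)} \quad\text{for all } x \in G.
\end{equation}

Finally, Hoeffding's inequality \cite{Hoe63} states that if $Z_1,\dots,Z_r$ are independent random variables with values in $[0,b]$ and common mean $\mu$, then
\begin{equation}\label{eqn.hoef}
\mathbb{P}\Big(\Big|\frac{1}{r}\sum_{i=1}^r{Z_i} - \mu\Big| \geq t\Big) \leq 2\exp(-2rt^2/b^2) \quad\text{for all } t>0.
\end{equation}

\section{An outline of the proof}\label{sec.sketch}

The whole argument concerns the balls of a single function, and it has three steps.

\subsection*{Sampling from $S$}
Let $g(y)$ be the proportion of $s \in S$ with $y+s \in A+S$.  This function equals $1$ on $A$, which is the observation of L{\'o}pez and Ross exploited in \cite{San12}.  We take $f=g^p$ with $p$ of order $\log 2K$, so that the points where $g\leq 1/2$ are negligible.  It follows at once that $B_1 \subset (A-A)+(S-S)$ and that $B_1$ is not much larger than $A+S$.  A variance calculation and the pigeonhole argument of \cite{CS10} then show that $|B_1| \leq e^d|B_{1/32}|$ with $d=O(\log^32K)$.

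The closest earlier work here is \cite[\S3.2]{HKL26}, where $L^2$-almost-periods of the exponential of a convolution are found with the same order of samples.  Our version needs no ambient density and no variational choice of the function.  An almost invariant function in $L^2$ is also central to \cite{PRS26}.

\subsection*{Sampling from $\wh{G}$}
By (\ref{eqn.plan}), $\|x\|_f^2$ is an average over characters.  If we sample $O(d)$ of them, the empirical average is accurate on all of $B_1$ apart from a set of size less than $|B_{1/32}|/2$.  Both $\|\cdot\|_f$ and its empirical version are subadditive, so a translation by an element of $B_{1/32}$ lets us avoid the exceptional set altogether.  The outcome is a gap property: \emph{an element of $B_{1/2}$ on which the sampled characters are close to $1$ must lie in $B_{1/4}$}.

Random characters were used to find almost-periods by Croot, {\L}aba and Sisask \cite{CLS13}, and approximating a positive definite function in this way is the `random features' method of Rahimi and Recht \cite{RR07}.  We have not seen the deduction of the gap property, or its use in place of Chang's theorem, elsewhere.

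\subsection*{Choosing generators}
Since $B_{1/4}+B_{1/4} \subset B_{1/2}$, the gap property says that we can keep adding elements of $B_{1/4}$ without leaving it, for as long as the sampled characters stay near $1$.  In $\F_2^n$ this finishes the proof: the elements of $B_{1/4}$ annihilated by those characters form a large subgroup.  In general the arguments of the characters give coordinates in $\R^{O(d)}$, as in \cite{Ruz94}, and we pick short independent vectors greedily.  The count is the familiar Gram-Schmidt argument for a weak form of Minkowski's second theorem, and we give it in full.

\section{Almost-periods of a power of a convolution}\label{sec.ap}

Our goal in this section is the following result, which is the only place where the sets $A$ and $S$ enter.

\begin{proposition}\label{prop.ap}
Suppose that $A$, $S$ and $K$ are as in Theorem \ref{thm.main} and $\epsilon \in (0,1]$.  Then there is a non-zero, finitely supported $f:G \rightarrow \R$ whose balls satisfy
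\begin{enumerate}
\item $B_1 \subset (A-A)+(S-S)$;
\item $|B_1| \leq 2K|A+S|$;
\item $|B_\epsilon| \geq |A|/(2K^n)$ for some $n=O(\epsilon^{-2}\log^2(2K/\epsilon))$.
\end{enumerate}
\end{proposition}

Put $D:=A+S$, $p:=\lceil \log_2(32K\epsilon^{-2})\rceil$, $m:=\lceil 64p\epsilon^{-2}\rceil$ and $n:=pm$, and define
\begin{equation*}
g(y):=\frac{1}{|S|}\sum_{s \in S}{1_D(y+s)} \quad\text{and}\quad f(y):=g(y)^p.
\end{equation*}
Then $0 \leq f \leq g \leq 1$, and $f=1$ on $A$.  Hence
\begin{equation}\label{eqn.mass}
\sum_{y \in G}{g(y)}=|D| \leq K|A| \leq K\|f\|_2^2.
\end{equation}
We estimate each of the $p$ factors of $f$ from its own batch of $m$ samples.  For an array $\mathbf{s}=(s_{ij}) \in S^n$, indexed by $1 \leq i \leq p$ and $1 \leq j \leq m$, let
\begin{equation*}
F_{\mathbf{s}}(y):=\prod_{i=1}^p{\Big(\frac{1}{m}\sum_{j=1}^m{1_D(y+s_{ij})}\Big)},
\end{equation*}
and call $\mathbf{s}$ \emph{good} if $\|F_{\mathbf{s}}-f\|_2 \leq \frac{\epsilon}{2}\|f\|_2$.

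\begin{lemma}\label{lem.good}
At least half of the arrays in $S^n$ are good.
\end{lemma}
\begin{proof}
Choose $\mathbf{s} \in S^n$ uniformly at random and fix $y \in G$.  The $p$ factors of $F_{\mathbf{s}}(y)$ are independent, and each has mean $g(y)$ and variance at most $g(y)/m$.  So
\begin{equation*}
\E F_{\mathbf{s}}(y)=f(y) \quad\text{and}\quad \E F_{\mathbf{s}}(y)^2 \leq \big(g(y)^2+g(y)/m\big)^p.
\end{equation*}
If $g(y) \geq 1/2$ then, as $2p/m \leq 1$, the variance of $F_{\mathbf{s}}(y)$ is at most
\begin{equation*}
\big((1+2/m)^p-1\big)f(y)^2 \leq (4p/m)f(y)^2.
\end{equation*}
If $g(y)<1/2$ then, as $0 \leq F_{\mathbf{s}} \leq 1$, the variance is at most $\E F_{\mathbf{s}}(y)=g(y)^p \leq 2^{1-p}g(y)$.  Summing over $y$ and using (\ref{eqn.mass}),
\begin{equation*}
\E\|F_{\mathbf{s}}-f\|_2^2 \leq (4p/m+2^{1-p}K)\|f\|_2^2 \leq \frac{\epsilon^2}{8}\|f\|_2^2.
\end{equation*}
Now apply Markov's inequality.
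\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.ap}]
(1)  Suppose that $x \not\in D-D=(A-A)+(S-S)$.  For any $y$, no $s \in S$ has both $y+s$ and $y+x+s$ in $D$.  Thus $g(y)+g(y+x) \leq 1$, and so $g(y)g(y+x) \leq 1/4$.  By (\ref{eqn.mass}) and the choice of $p$,
\begin{equation*}
\langle \rho_x(f),f\rangle = \sum_{y}{\big(g(y)g(y+x)\big)^p} \leq 4^{1-p}\sum_y{g(y)} \leq 4^{1-p}K\|f\|_2^2<\tfrac{1}{2}\|f\|_2^2,
\end{equation*}
and (\ref{eqn.ball}) shows that $x \not\in B_1$.

(2)  The numbers $\langle \rho_x(f),f\rangle$ are non-negative and their sum over $x \in G$ is $\|f\|_1^2 \leq |D|^2$.  By (\ref{eqn.ball}) each $x \in B_1$ contributes at least $|A|/2$, so $|B_1| \leq 2|D|^2/|A| \leq 2K|D|$.

(3)  Write $\mathbf{s}+a$ for the result of adding $a$ to every entry of $\mathbf{s}$.  There are at least $|S|^n|A|/2$ pairs $(\mathbf{s},a)$ with $\mathbf{s}$ good and $a \in A$.  The map $(\mathbf{s},a) \mapsto \mathbf{s}+a$ sends them into $D^n$, which has at most $K^n|S|^n$ elements, so some fibre contains at least $|A|/(2K^n)$ pairs.

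Fix one pair $(\mathbf{s},a)$ in this fibre.  Any pair $(\mathbf{s}',a')$ in the fibre has $\mathbf{s}'=\mathbf{s}+x$ with $x:=a-a'$, and different pairs give different values of $x$.  Since $F_{\mathbf{s}'}=\rho_x(F_{\mathbf{s}})$ and both arrays are good,
\begin{equation*}
\|\rho_x(f)-f\|_2 \leq \|\rho_x(f-F_{\mathbf{s}})\|_2+\|F_{\mathbf{s}'}-f\|_2 \leq \epsilon\|f\|_2.
\end{equation*}
All these values of $x$ therefore lie in $B_\epsilon$.
\end{proof}

\section{Random characters and the gap property}\label{sec.char}

In this section and the next, $f$ is any non-zero, finitely supported real function on $G$.  We show that if its balls grow slowly between two fixed radii, then a few characters control $\|\cdot\|_f$ at \emph{every} point of $B_{1/2}$.

\begin{proposition}\label{prop.char}
Suppose that $\epsilon \in (0,1/2]$ and $|B_1| \leq e^d|B_\epsilon|$, and put $r:=\lceil 8\epsilon^{-4}(d+2)\rceil$.  Then there are $\gamma_1,\dots,\gamma_r \in \wh{G}$ such that
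\begin{equation*}
\|x\|_f \leq \max_{1 \leq i \leq r}{|1-\gamma_i(x)|}+4\epsilon \quad\text{for all } x \in B_{1/2}.
\end{equation*}
\end{proposition}
\begin{proof}
Draw $\gamma_1,\dots,\gamma_r$ independently from $\sigma$ and put
\begin{equation*}
N(x):=\Big(\frac{1}{r}\sum_{i=1}^r{|1-\gamma_i(x)|^2}\Big)^{1/2} \quad\text{and}\quad E:=\big\{z \in B_1: \big|N(z)-\|z\|_f\big|>\epsilon\big\}.
\end{equation*}
We have $N(x+y) \leq N(x)+N(y)$, because $|1-\gamma(x+y)| \leq |1-\gamma(x)|+|1-\gamma(y)|$ for every character $\gamma$.

If $z \in E$ then $|N(z)^2-\|z\|_f^2|>\epsilon^2$.  For a fixed $z$ this has probability at most $2\exp(-r\epsilon^4/8) \leq 2e^{-d-2}$, by (\ref{eqn.plan}) and by (\ref{eqn.hoef}) with $b=4$.  Hence $\E|E| \leq 2e^{-2}|B_\epsilon|$, and we may fix the characters so that $|E|<|B_\epsilon|/2$.

Now let $x \in B_{1/2}$.  The sets $E$ and $E-x$ are too small to cover $B_\epsilon$, so there is a $y \in B_\epsilon$ with neither $y$ nor $x+y$ in $E$.  Both points lie in $B_1$, and so
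\begin{equation*}
N(y) \leq \|y\|_f+\epsilon \leq 2\epsilon \quad\text{and}\quad \|x+y\|_f \leq N(x+y)+\epsilon.
\end{equation*}
It follows that
\begin{equation*}
\|x\|_f \leq \|x+y\|_f+\epsilon \leq N(x)+N(y)+2\epsilon \leq N(x)+4\epsilon,
\end{equation*}
and $N(x) \leq \max_i|1-\gamma_i(x)|$.
\end{proof}

\section{Short vectors and coset progressions}\label{sec.prog}

It remains to turn the gap property into a progression.

\begin{proposition}\label{prop.prog}
Suppose that $r \geq 1$ and $\gamma_1,\dots,\gamma_r \in \wh{G}$ satisfy
\begin{equation}\label{eqn.gap}
\{x \in B_{1/2}: |1-\gamma_i(x)| \leq 1/8 \text{ for all } i\} \subset B_{1/4}.
\end{equation}
Then $B_{1/4}$ contains a proper symmetric coset progression $M$ of dimension at most $r$ with $|M| \geq (56r^2)^{-r}|B_{1/8}|$.
\end{proposition}

Let $v(x) \in (-\pi,\pi]^r$ be the vector of arguments of $\gamma_1(x),\dots,\gamma_r(x)$, and write $|\cdot|$ for Euclidean length.  The map $v$ is a homomorphism modulo $2\pi\Z^r$, and any vector of length less than $\pi$ which is congruent to $v(x)$ is equal to $v(x)$.  Note also that $|1-\gamma_i(x)| \leq |v(x)|$ for each $i$.

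\begin{lemma}\label{lem.add}
Suppose that (\ref{eqn.gap}) holds, and that $y_1,\dots,y_t \in B_{1/4}$ have $\sum_j{|v(y_j)|} \leq 1/8$.  Then $y:=\sum_j{y_j}$ lies in $B_{1/4}$, and $v(y)=\sum_j{v(y_j)}$.
\end{lemma}
\begin{proof}
The vector $\sum_j{v(y_j)}$ is congruent to $v(y)$ and has length at most $1/8$, so it equals $v(y)$.  By induction on $t$ we have $y-y_t \in B_{1/4}$, whence $y \in B_{1/2}$.  Then (\ref{eqn.gap}) gives $y \in B_{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.prog}]
Put $\delta:=1/(8r)$ and
\begin{equation*}
H:=\{x \in B_{1/4}: v(x)=0\}, \qquad Y:=\{x \in B_{1/4}: |v(x)| \leq \delta\}.
\end{equation*}
The set $H$ is finite, contains $0$, and is closed under addition by Lemma \ref{lem.add}, so it is a subgroup.

Choose $x_1,x_2,\ldots \in Y$ in turn, taking $x_j$ to minimise $|v(x_j)|$ subject to $v(x_j)$ lying outside the real span of $v(x_1),\dots,v(x_{j-1})$.  The process stops after $k \leq r$ steps, when the span contains $v(Y)$.  Put $\lambda_j:=|v(x_j)|$ for $j \leq k$ and $\lambda_j:=\delta$ for $k<j \leq r$, so that $0<\lambda_1 \leq \dots \leq \lambda_r \leq \delta$.  With $L_j:=\lfloor \delta/\lambda_j\rfloor \geq 1$, define
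\begin{equation*}
M:=\{h+l_1x_1+\dots+l_kx_k: h \in H,\ l_j \in \Z,\ |l_j| \leq L_j\}.
\end{equation*}
Since $v(-x_j)=-v(x_j)$ and $\sum_{j \leq k}{L_j\lambda_j} \leq r\delta=1/8$, Lemma \ref{lem.add} applies to each of these sums.  It shows that $M \subset B_{1/4}$ and that $v(h+\sum_j{l_jx_j})=\sum_j{l_jv(x_j)}$.  By linear independence this vector determines the $l_j$, so $M$ is proper.  In particular
\begin{equation}\label{eqn.size}
|M|=|H|\prod_{j=1}^k{(2L_j+1)} \geq |H|\prod_{j=1}^r{\frac{\delta}{\lambda_j}}.
\end{equation}

To compare this with $|B_{1/8}|$, take an orthonormal basis $u_1,\dots,u_r$ of $\R^r$ such that $u_1,\dots,u_j$ and $v(x_1),\dots,v(x_j)$ have the same span for each $j \leq k$.  Partition $B_{1/8}$ into classes according to the $r$ integers
\begin{equation*}
\big\lfloor \sqrt{r}\,\langle v(x),u_j\rangle/\lambda_j \big\rfloor \qquad (1 \leq j \leq r).
\end{equation*}
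As $|v(x)| \leq \pi\sqrt{r}$, the $j$th integer takes at most $2\pi r/\lambda_j+2 \leq 7r/\lambda_j=56r^2\delta/\lambda_j$ values.  By (\ref{eqn.size}) there are at most $(56r^2)^r|M|/|H|$ classes, and it suffices to show that each lies in a coset of $H$.

Suppose that $x$ and $x'$ are in the same class, and put $w:=v(x)-v(x')$.  Then $|\langle w,u_j\rangle|<\lambda_j/\sqrt{r}$ for every $j$, so $|w|<\delta$.  Hence $w=v(x-x')$ and $x-x' \in Y$.  If $w \neq 0$, let $j$ be the largest index with $\langle w,u_j\rangle \neq 0$.  We have $j \leq k$, since $v(Y)$ lies in the span of $u_1,\dots,u_k$.  But then $w$ is outside the span of $v(x_1),\dots,v(x_{j-1})$, while
\begin{equation*}
|w|^2<(\lambda_1^2+\dots+\lambda_j^2)/r \leq \lambda_j^2.
\end{equation*}
This contradicts the choice of $x_j$.  So $w=0$ and $x-x' \in H$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec.pf}

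The last two sections combine into a statement about an arbitrary function.

\begin{theorem}\label{thm.core}
Suppose that $f:G \rightarrow \R$ is non-zero and finitely supported, and that its balls have $|B_1| \leq e^d|B_{1/32}|$ for some $d \geq 1$.  Then $B_{1/4}$ contains a proper symmetric coset progression $M$ with
\begin{equation*}
\dim M=O(d) \quad\text{and}\quad |M| \geq \exp(-O(d\log 2d))|B_{1/32}|.
\end{equation*}
\end{theorem}
\begin{proof}
Proposition \ref{prop.char} with $\epsilon=1/32$ gives $r=O(d)$ characters satisfying (\ref{eqn.gap}), since $1/8+4\epsilon=1/4$.  Apply Proposition \ref{prop.prog} and note that $B_{1/32} \subset B_{1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $f$ be given by Proposition \ref{prop.ap} with $\epsilon=1/32$.  Then $n=O(\log^22K)$, and
\begin{equation*}
|B_{1/32}| \geq \frac{|A+S|}{2K^{n+1}} \quad\text{and}\quad |B_1| \leq 2K|A+S| \leq 4K^{n+2}|B_{1/32}|.
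\end{equation*}
Theorem \ref{thm.core} applies with $d=\log(4K^{n+2})=O(\log^32K)$.  The resulting progression has the stated dimension and size, and it lies in $B_1 \subset (A-A)+(S-S)$.
\end{proof}

\section{Concluding remarks}\label{sec.rem}

\subsection*{Groups of bounded exponent}
Here the choice of generators in \S\ref{sec.prog} is unnecessary, and the factor $\log(2\log 2K)$ disappears with it.

\begin{corollary}
Suppose that $A$, $S$ and $K$ are as in Theorem \ref{thm.main} and that $G$ has exponent $q \geq 2$.  Then $(A-A)+(S-S)$ contains a subgroup of size at least $q^{-O(\log^32K)}|A+S|$.
\end{corollary}
\begin{proof}
Take $f$ and the $r=O(\log^32K)$ characters used in \S\ref{sec.pf}, and let $H$ be the subgroup from \S\ref{sec.prog}.  The map $v$ takes at most $q^r$ values, and two elements of $B_{1/8}$ with the same value differ by an element of $H$.  So $|H| \geq q^{-r}|B_{1/8}|\geq q^{-r}|A+S|/(2K^{n+1})$.
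\end{proof}

The corresponding result in \cite{San12} has exponent $4$.  In $\F_2^n$ the corollary is the small-doubling form of the cubic bounds of \cite{Fei26} and \cite{HKL26}.

\subsection*{The exponent}
The three logarithms in Theorem \ref{thm.main} all arise in \S\ref{sec.ap}: there are $p$ batches, each has $m$ samples, and every sample costs a factor of $K$.  Theorem \ref{thm.core} loses only a constant factor in the dimension.  Any better construction of $f$ would therefore improve Theorem \ref{thm.main} in all Abelian groups at once.

If one asks only that $A$ be covered by few translates of a convex coset progression, and not that the progression lie in $2A-2A$, then more is known.  The exponent $3+o(1)$ appears in \cite{San13}, using an idea of Konyagin, and Raghavan \cite{Rag25} has reduced it to $1+o(1)$.  We do not know whether the present method can approach that bound.

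\begin{thebibliography}{HKL26}

\bibitem[Bog39]{Bog39}
N.~Bogolio\`uboff.
Sur quelques propri\'et\'es arithm\'etiques des presque-p\'eriodes.
\emph{Ann. Chaire Phys. Math. Kiev}, 4:185--205, 1939.

\bibitem[Cha02]{Cha02}
M.-C. Chang.
A polynomial bound in Freiman's theorem.
\emph{Duke Math. J.}, 113(3):399--419, 2002.

\bibitem[C{\L}S13]{CLS13}
E.~Croot, I.~{\L}aba and O.~Sisask.
Arithmetic progressions in sumsets and $L^p$-almost-periodicity.
\emph{Combin. Probab. Comput.}, 22(3):351--365, 2013.

\bibitem[CS10]{CS10}
E.~Croot and O.~Sisask.
A probabilistic technique for finding almost-periods of convolutions.
\emph{Geom. Funct. Anal.}, 20(6):1367--1396, 2010.

\bibitem[Fei26]{Fei26}
Y.~Fei.
Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma.
arXiv:2611.38354, 2026.

\bibitem[GR07]{GR07}
B.~Green and I.~Z. Ruzsa.
Freiman's theorem in an arbitrary abelian group.
\emph{J. Lond. Math. Soc. (2)}, 75(1):163--175, 2007.

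\bibitem[HKL26]{HKL26}
K.~Hosseini, Z.~Kelley and S.~Lovett.
Improvements and barriers on the Bogolyubov--Ruzsa theorem.
arXiv:2612.03344, 2026.

\bibitem[Hoe63]{Hoe63}
W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
\emph{J. Amer. Statist. Assoc.}, 58(301):13--30, 1963.

\bibitem[PRS26]{PRS26}
J.~Polcyn, C.~Reiher and T.~Schoen.
The last Schoen theorem.
arXiv:2612.02101, 2026.

\bibitem[Rag25]{Rag25}
R.~Raghavan.
Improved bounds for the Freiman-Ruzsa theorem.
arXiv:2512.11217, 2025.

\bibitem[RR07]{RR07}
A.~Rahimi and B.~Recht.
Random features for large-scale kernel machines.
In \emph{Advances in Neural Information Processing Systems 20}, 2007.

\bibitem[Rud62]{Rud62}
W.~Rudin.
\emph{Fourier analysis on groups}.
Interscience, New York, 1962.

\bibitem[Ruz94]{Ruz94}
I.~Z. Ruzsa.
Generalized arithmetical progressions and sumsets.
\emph{Acta Math. Hungar.}, 65(4):379--388, 1994.

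\bibitem[San12]{San12}
T.~Sanders.
On the Bogolyubov--Ruzsa lemma.
\emph{Anal. PDE}, 5(3):627--655, 2012.

\bibitem[San13]{San13}
T.~Sanders.
The structure theory of set addition revisited.
\emph{Bull. Amer. Math. Soc.}, 50(1):93--127, 2013.

\bibitem[Sch11]{Sch11}
T.~Schoen.
Near optimal bounds in Freiman's theorem.
\emph{Duke Math. J.}, 158(1):1--12, 2011.

\end{thebibliography}

\end{document}
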